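# Almost logarithmic diameter for random Cayley graphs of finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ there is a constant $k$ such that $k$ random elements of any nonabelian finite simple group $G$ give, with high probability, a Cayley graph of diameter at most $(\log|G|)^{1+\varepsilon}$. This proves Babai's conjecture for a bounded number of random generators, with an essentially optimal exponent. For $A_n$ it lowers the known bound from $O(n^2\log n)$ to $n^{1+\varepsilon}$. We also show that $O(\log\log|G|)$ random elements make $G$ an expander, an exponential improvement on the Alon–Roichman theorem for simple groups.

## 1. Introduction

For $x=(x_1,\dots,x_k)\in G^k$, let $\mathrm{Cay}(G,x)$ be the Cayley graph with generators $x_i^{\pm1}$. Put
$$H_x=\sum_{i=1}^k(2-x_i-x_i^{-1})\in\mathbb C[G].$$
For a unitary representation $\rho$, put $\mathrm{gap}(\rho,x)=\lambda_{\min}(\rho(H_x))/2k$. The spectral gap of the graph is the minimum of this over nontrivial irreducible $\rho$. Random elements are uniform and independent. "With high probability" (w.h.p.) means with probability tending to $1$ as $|G|\to\infty$.

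For a simple group $G$, let $n$ be the degree if $G$ is alternating, the dimension of the natural module $\mathbb F_q^n$ if $G$ is classical, and $2$ otherwise.

### Previous results

Babai's conjecture [BS] says that every connected Cayley graph of a nonabelian finite simple group has diameter $(\log|G|)^{O(1)}$. The case of a bounded number of random generators is a long-standing subproblem; see [EJ, §1]. The best results we know of are as follows.

- **Bounded rank.** Two random generators give an expander, by Breuillard, Green, Guralnick and Tao [BGGT].
- **Alternating groups.** Helfgott, Seress and Zuk [HSZ] obtained diameter $n^2(\log n)^{O(1)}$ with two generators. Eberhard and Jezernik [EJ] obtained $O(n^2\log n)$ with three, and remarked that decreasing the exponent $2$ "appears to require a radically new idea".
- **Classical groups of unbounded rank.** Eberhard and Jezernik obtained $q^2n^{O(1)}$ with $q^{C}$ generators. Eberhard [E], building on [EJ] and on work of Garonzi, Halasi and Somlai, obtained $n^{O(\log q)}$ with three generators for non-orthogonal groups with $\log q<cn/\log^2n$. The problem was open when both $n$ and $q$ grow.
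- **Expansion in unbounded rank.** By Alon and Roichman [AR], $O(\log|G|)$ random elements give an expander. Cassidy [C] proved that two random permutations have a near-optimal gap on $r$-tuples for $r\le n^\alpha$, $\alpha<1/20$.

### New results

In Theorems 1–3, $G$ ranges over all nonabelian finite simple groups and $x\in G^k$ is random.

**Theorem 1.** *For every $\varepsilon>0$ there are $k$ and $C$ such that w.h.p.*
$$\operatorname{diam}\mathrm{Cay}(G,x)\le Cn^{\varepsilon}\log|G|.$$

Since $n=O(\log|G|)$, this gives the bound in the abstract. The trivial lower bound has order $\log|G|$.

**Theorem 2.** *There are absolute constants $C,c>0$ such that, if $k\ge C\log n$, then w.h.p. $\mathrm{Cay}(G,x)$ has spectral gap at least $c$.*

The Alon–Roichman theorem uses order $n\log n$ generators for $A_n$, and order $n^2\log q$ for a classical group.

**Theorem 3.** *For every $\varepsilon>0$ there are $k$ and $c>0$ such that w.h.p. $\mathrm{gap}(\rho,x)\ge c$ for all nontrivial irreducible $\rho$ with $\log\dim\rho\le n^{-\varepsilon}\log|G|$.*

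In particular, boundedly many random elements of $A_n$ expand on $n^{1-\varepsilon}$-tuples.

**Theorem 4.** *There is an absolute constant $C$ with the following property. If $\rho$ is a nontrivial irreducible unitary representation of degree $D$ of any finite group, and $k\ge C\log\log(3D)$, then*
$$\mathbb E\Big\|\frac1k\sum_{i=1}^k\rho(x_i)\Big\|^2\le\frac{40}{41}.$$

Wigderson asked whether bounded $k$ suffices to keep this norm away from $1$. Lovett, Moore and Russell [LMR] showed that order $\log\log|G|$ can be necessary, so Theorem 4 has the optimal order.

The constant $k$ in Theorem 1 is large. We do not settle the case $k=2$, Babai's conjecture for arbitrary generators, or expansion of the whole Cayley graph with bounded $k$.

### Method

Narayanan [N] proved that geometric graphs have thresholds by replacing independent samples with the images of one sample under measure-preserving maps of controlled distortion. He obtains a spectral gap from a free group through Kesten's theorem. He extends it using the transversality of a projection and a rotated copy, and then uses it to amplify probabilities.

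We take the viewpoint of such maps to generating tuples, and the other steps have parallels in our proof. For words $a,b$, the map
$$(x,y)\mapsto(x,\ a(x)\,y\,b(x))$$
preserves uniform measure on $G^{k+1}$ and distorts the word metric by a factor at most $|a|+|b|+1$. In §5 we show that a very large number of such images of one random $y$ behave like free generators. Kesten's theorem then shows that small eigenvalues are rare. The transversality argument of §3 removes the remaining ones, and §6 alternates the two steps. In §8, an amplification argument moves a generator into a prescribed conjugacy class.

That last step is a form of the "$xw(y,z)$ trick" of [EJ], which goes back to Babai, Beals and Seress. The exposure argument in §4 follows Broder–Shamir and [EJ], with constants treated as in work of Bradford, Schneider and Thom on mixed identities. Products of conjugates were combined with character bounds in [GLPS, L].

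## 2. Conventions and quoted results

By [BGGT], in each bounded rank two random elements have a uniform spectral gap w.h.p. This gives Theorems 1–3 for bounded $n$. For Theorem 2, split the generators into pairs; by Markov's inequality, w.h.p. at least half of the pairs expand.

Fix $0<\delta\le1/20$. Constants may depend on $\delta$ only, and **$n$ is assumed sufficiently large in terms of $\delta$**.

Unless stated otherwise, $G$ is $A_n$ or one of the quasisimple groups $\mathrm{SL},\mathrm{SU},\mathrm{Sp},\Omega$ acting on $V=\mathbb F_q^n$. In the orthogonal case $n$ is even if $q$ is even. Put $q_0=\sqrt q$ in the unitary case and $q_0=q$ otherwise. Uniform elements project to uniform elements of the simple quotient, and spectral gaps pass to it. Set
$$Q=n\ \text{ for }A_n,\qquad Q=q^n\ \text{ for classical }G.$$
Then $|G|\le Q^n$ and $\log|G|\asymp n\log Q$.

An element of $A_n$ is *good* if it has at most $n^{1-\delta}$ fixed points, and *very good* if it has at most $n^{1-3\delta}$. An element of a classical group is *good* if all its eigenspaces have dimension at most $9n/10$, and *very good* if they have dimension at most $3n/4$. Only eigenvalues in $\mathbb F_q$ matter here, by Galois conjugation.

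We write $D=\dim\rho$ and $\tau=D^{-1}\operatorname{tr}$, and often omit $\rho$ from formulas. We use the following results.

**(F1) Degrees.** Every nontrivial irreducible representation has $D\ge Q^{1/3}$ ([LaSe] for classical groups). There are at most $Q^{\sqrt n}$ of them, by [FG] and the standard bound for partitions. For fixed $s>0$ and $n\ge n_0(s)$, we have $\sum_{\rho\ne1}D^{-s}\to0$ as $|G|\to\infty$ [LiS2, LiS3].

**(F2) Characters.** There is $\sigma=\sigma(\delta)\in(0,1/2]$ such that $|\tau(\rho(g))|\le D^{-\sigma}$ for all irreducible $\rho$ and all good $g$.

For classical groups this follows from the Larsen–Tiep bound $|\chi(g)|\le\chi(1)^{1-c\,\mathrm{supp}(g)/n}$ [LT, Theorem A and §§5–6]. Here $c>0$ is absolute and $\mathrm{supp}(g)$ is the least codimension of an eigenspace.

For $S_n$, Larsen and Shalev [LaSh] prove $|\chi(g)|\le\chi(1)^{1-\log(n/f)/(2\log n)+o(1)}$, where $f=\max(1,\mathrm{fix}(g))$. Character ratios are unchanged on passing to $A_n$, except for split characters at elements with distinct odd cycle lengths. Those elements have centralisers of order at most $n^{\sqrt n}$, and split characters have degree $e^{\Omega(n)}$, so (F2) holds for them too.

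**(F3) Covering** [LiS1]. If $\mathcal C$ is a nontrivial conjugacy class of a nonabelian finite simple group $S$, then $\mathcal C^j=S$ for some $j=O(\log|S|/\log|\mathcal C|)$.

**(F4) Kesten's theorem** [K]. The simple random walk operator on the free group $F_N$ has norm $\sqrt{2N-1}/N$.

**(F5) Matrix Hoeffding bound** [AW]. Let $X_1,\dots,X_N$ be independent mean-zero Hermitian matrices of norm at most $2$. Then $\mathbb E\,\tau(e^{\lambda\sum X_i})\le e^{2N\lambda^2}$. Hence the expected proportion of eigenvalues of $N^{-1}\sum X_i$ that are at least $\theta>0$ is at most $e^{-N\theta^2/8}$.

For a Hermitian matrix $A$, let $\nu(A,E)$ be the proportion of its eigenvalues strictly below $E$. By min–max, $\nu(A,E)\le\eta$ if and only if $\langle Av,v\rangle\ge E\|v\|^2$ on some subspace of codimension at most $\eta D$. In particular,
$$\nu(A+A',E+E')\le\nu(A,E)+\nu(A',E').\tag{1}$$

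We have $\langle H_xv,v\rangle=\sum_i\|x_iv-v\|^2$ and $H_{x,y}=H_x+H_y$. The element $\mu_t=e^{-tH_x}$ is a symmetric probability measure on $G$. It is the law of simple random walk after a Poisson number of steps with mean $2kt$.

## 3. From few small eigenvalues to none

In Lemma 5 and Proposition 6, $G$ is any finite group and $\rho$ is irreducible.

**Lemma 5.** *Let $P$ be an orthogonal projection with $\tau(P)\le\eta$, and let $y\in G^{16}$ be random. With probability at least $1-256\eta^{1/4}$, there is a subspace of codimension at most $\eta^{7/4}D$ on which*
$$\langle H_yv,v\rangle\ge8\|Pv\|^2-2\|v\|^2.$$

*Proof.* Put $P_i=y_i^{-1}Py_i$. Schur's lemma gives $\mathbb EP_i=\tau(P)I$, so $\mathbb E\operatorname{tr}(P_iP_j)\le\eta^2D$ for $i\ne j$. By Markov's inequality, with the stated probability,
$$\sum_{i\ne j}\operatorname{tr}(P_iP_j)\le\eta^{7/4}D.$$

Define $Lv=(P_iv)_i\in\bigoplus_i\operatorname{im}P_i$. The sum above equals $\|LL^*-I\|_{\rm HS}^2$. Therefore $L^*L=\sum P_i$ has at most $\eta^{7/4}D$ eigenvalues greater than $2$. If $v$ is orthogonal to their eigenvectors, then
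$$16\|Pv\|^2\le2\sum_i\|Py_iv\|^2+2\sum_i\|y_iv-v\|^2\le4\|v\|^2+2\langle H_yv,v\rangle.\qquad\square$$

To iterate this without degrading the gap, we follow many spectral thresholds at once.

**Proposition 6.** *Let $B\ge1$ be an integer and let $A$ be positive semidefinite. Suppose $\nu(A,8B)\le\eta$ and $\eta^{(3/2)^B}<1/D$. For random $y\in G^{32B}$,*
$$\mathbb P\big(A+\rho(H_y)\ge4B\big)\ge1-512B^2\eta^{1/4}.$$

*Proof.* We may assume $2B\eta^{1/4}\le1$, as otherwise the claim is vacuous. Split $y$ into $2B$ blocks of size $16$. Let $A_j$ be the sum of $A$ and the operators $H$ of the first $j$ blocks. Put
$$\eta_b=\eta^{(3/2)^b},\qquad E_{j,b}=8\min(B,\,j-b+1)-2j.$$
Since $A_j\ge A$, we always have $\nu(A_j,E_{j,0})\le\eta_0$. We show by induction on $j\le2B$ that, outside the failure events of Lemma 5,
$$\nu(A_j,E_{j,b+1})\le j\eta_b^{7/4}\le\eta_{b+1}\qquad(0\le b<B).\tag{2}$$
For $j=0$ this holds because $E_{0,b+1}\le0$.

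Assume (2) for $j$, and fix $b$. Put $\alpha=E_{j,b+1}$ and $\beta=E_{j,b}$. Then $\alpha\le\beta\le\alpha+8$ and $E_{j+1,b+1}=\beta-2$. Let $P$ be the spectral projection of $A_j$ onto eigenvalues below $\beta$, so $\tau(P)\le\eta_b$.

Apply Lemma 5 to $P$ and the next block. Intersect the resulting subspace with the span of the eigenvectors of $A_j$ with eigenvalue at least $\alpha$. The intersection has codimension at most $(j+1)\eta_b^{7/4}D$, and on it
$$\langle A_{j+1}v,v\rangle\ge(\alpha+8)\|Pv\|^2+\beta\|v-Pv\|^2-2\|v\|^2\ge(\beta-2)\|v\|^2.$$
This proves (2) for $j+1$.

We used Lemma 5 a total of $2B^2$ times, each with conditional failure probability at most $256\eta^{1/4}$. Finally, $E_{2B,B}=4B$ and $\eta_B<1/D$, so $A_{2B}$ has no eigenvalue below $4B$. $\square$

**Proof of Theorem 4.** Put $B=\lfloor(k-1)/40\rfloor$. For large $C$, the integer $B$ is large and $(3/2)^B\ge\log(3D)$.

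Let $A$ be the operator $H$ of $8B$ random elements. By (F5), $\mathbb E\,\nu(A,8B)\le e^{-B}$. Apply Markov's inequality and Proposition 6 with $\eta=e^{-B/2}$. They show that $k-1$ random elements satisfy $H\ge4B$ with probability at least $1/2$.

For each $j$, the tuple $x^{(j)}=(x_j^{-1}x_i)_{i\ne j}$ is uniform. With $R=k^{-1}\sum\rho(x_i)$ we have
$$R^*R=\frac1k\sum_j\Big(I-\frac{H_{x^{(j)}}}{2k}\Big).$$
Hence $\mathbb E\|R\|^2\le1-B/k\le40/41$. $\square$

We now return to the groups of §2.

**Corollary 7.** *Fix $\gamma,\kappa\in(0,1]$. There is $k'$ such that, for large $n$, any tuple $x$ and random $y\in G^{k'}$, the following holds w.h.p., uniformly in $x$. Every nontrivial irreducible $\rho$ with $\nu(\rho(H_x),\gamma)\le D^{-\kappa}$ satisfies $\rho(H_{x,y})\ge\gamma/2$.*

*Proof.* Choose $B$ with $(3/2)^B>1/\kappa$. Apply Proposition 6 with $A=(8B/\gamma)\rho(H_x)$ and $\eta=D^{-\kappa}$. Since $8B/\gamma\ge1$, its conclusion implies $H_x+H_y\ge\gamma/2$. The total failure probability is at most $512B^2\sum_{\rho\ne1}D^{-\kappa/4}$, which tends to $0$ by (F1). $\square$

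## 4. Words with constants

An *admissible word* of length $\ell\ge1$ is an expression
$$w=c_\ell\xi_\ell c_{\ell-1}\cdots c_1\xi_1c_0,\qquad c_i\in G,\quad \xi_i\in\{y_1^{\pm1},y_2^{\pm1}\},$$
in which $c_i$ is very good whenever $\xi_{i+1}=\xi_i^{-1}$. We call such indices $i$ *critical*. A nontrivial reduced word in $F_2$ is admissible and has no critical index.

**Lemma 8.** *Let $w$ be admissible of length $\ell$, and let $y_1,y_2$ be random.*

*(a) If $\ell\le n^\delta$, then $\mathbb P(w\text{ is not good})\le Q^{-n^{1-5\delta}}$.*

*(b) If $G$ is classical and $\ell\le n/100$, then $\mathbb P(w\text{ is not good})\le Q^{-n/(2000\ell)}$. If also $w$ has no critical index, then $\mathbb P(w\text{ is not very good})\le Q^{-1/4}$.*

*Proof.* Choose independent uniform points, or vectors, $v_1,\dots,v_r$. Compute $wv_1,\dots,wv_r$ in turn, revealing values of the letters only when they are queried. There are $s=r\ell$ queries. A query is *fresh* if its argument lies outside the set on which that letter is already known. For classical groups this set is a subspace. All bounds below are conditional on the earlier trajectories.

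*Alternating groups.* Take $r=\lfloor n^{1-4\delta}\rfloor$, so that $s\le f:=n^{1-3\delta}$. The answer to a fresh query is uniform on at least $n/2$ points. The first query of a trajectory is fresh except with probability at most $s/n$.

Suppose query $i$ is fresh and has answer $u$. Let $U$ consist of the argument of query $i$ and the points at which $\xi_{i+1}$ was known before it. Then $|U|\le s$. Query $i+1$ is fresh unless $c_iu\in U$, or $i$ is critical and $c_iu=u$. This has probability at most $2(s+f)/n$. If the last query is fresh, the trajectory ends at its starting point with probability at most $2/n$.

So each trajectory closes with probability at most $4\ell(s+f)/n\le8n^{-2\delta}$. An element that is not good fixes all the $v_j$ with probability at least $n^{-\delta r}$. Hence
$$\mathbb P(w\text{ is not good})\le(8n^{-\delta})^r\le n^{-n^{1-5\delta}}.$$

*Classical groups.* Take $r=\lfloor n/(100\ell)\rfloor$, so that $s\le n/100$. By Witt's lemma, the answer to a fresh query is uniform on a set of size at least
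$$q^{n-s-1}-q^s-q^{n/2}\ge q^{n-s-2};\tag{3}$$
see [EJ, §3.2]. Define $U$ as before, taking the linear span. Query $i+1$ is fresh unless $c_iu\in U$, or $i$ is critical and $(c_i-\lambda)u\in U$ for some $\lambda\in\mathbb F_q$. This excludes at most $q^{s+1+3n/4}$ vectors $u$, and at most $q^s$ if $i$ is not critical.

The first query is fresh except with probability at most $q^{s-n}$. At most $q$ answers to the last query give $wv_j\in\langle v_j\rangle$. So the event $wv_j\in\langle v_j\rangle$ has probability at most
$$(\ell+1)q^{2s+3-n/4}\le Q^{-1/5}.$$
For an element that is not good, all $r$ of these events occur with probability at least $Q^{-r/10}$. Hence $\mathbb P(w\text{ is not good})\le Q^{-r/10}\le Q^{-n/(2000\ell)}$. This also gives (a).

With no critical index, $\mathbb P(wv_1\in\langle v_1\rangle)\le(\ell+1)q^{2s+3-n}\le Q^{-1/2}$. For an element that is not very good, this event has probability at least $Q^{-1/4}$. The last assertion follows. $\square$

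Over very large fields we need longer words.

**Lemma 9.** *Let $G$ be classical with $q>n^{200}$. If $w\in F_2$ is nontrivial and reduced, of length $L\le q^{1/10}$, then for random $x\in G^2$,*
$$\mathbb P(w(x)\text{ is not very good})=O(n^4Lq^{-1/2}).$$

*Proof.* First we find a nonscalar value of $w$ on $\mathrm{SL}_2(q_0)$. Take $h_1=\mathrm{diag}(t,t^{-1})$ and $h_2=ch_1c^{-1}$, where $c\in\mathrm{SL}_2(q_0)$ has no zero entry. The coefficient of $t^L$ in $w(h_1,h_2)$ is a product of rank-one idempotents in which consecutive factors have nonzero product. It therefore has rank one and is not scalar. So $h=w(h_1,h_2)$ is nonscalar for all but at most $2L<q_0-1$ values $t\in\mathbb F_{q_0}^*$.

The group $G$ contains a copy of $\mathrm{SL}_2(q_0)$ acting on $V$ as a sum of natural modules and a trivial module of dimension at most $4$. When there is a form, take it block-diagonally in the stabiliser of a dual pair of maximal totally singular subspaces. The image $g_0$ of $h$ is a value of $w$ on $G$. Its centraliser in $\mathrm{End}(V)$ has dimension at most $n^2/2+O(n)$.

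An element that is not very good has a centraliser in $\mathrm{End}(V)$ of dimension greater than $9n^2/16$. So some minor $\Phi(g)$ of the map $X\mapsto gX-Xg$ is nonzero at $g_0$ and vanishes at every element that is not very good. Its degree is at most $n^2$. Let $Y=\{x\in G^2:\Phi(w(x))\ne0\}$. This set is nonempty.

Each root subgroup is parametrised by at most three elements of $\mathbb F_{q_0}$, and the entries of its elements and their inverses are polynomials of bounded degree in these. Apply the Schwartz–Zippel lemma on a left coset of a root subgroup of either factor of $G^2$. On that coset, $Y$ is empty or has density at least $1-\eta$, where $\eta=O(n^2L/q_0)\le1/2$. Hence $|Y\setminus Yu|\le2\eta|Y|$ for every element $u$ of a root subgroup.

By the Bruhat decomposition, every $g\in G^2$ is a product of $O(n^2)$ such elements. Thus $|Y\setminus Yg|=O(n^2\eta)|Y|$. Averaging over $g$ gives $1-|Y|/|G|^2=O(n^2\eta)$. $\square$

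## 5. One random generator behaves like many

**Proposition 10.** *Fix a tuple $x$ and a number $K\ge1$. Let $N\ge(\log|G|)^3$ and $m\ge1$ be integers, and let $0<t\le K\log N$. Suppose that*

*(i) $\mu_{2t}=e^{-2tH_x}$ gives mass at most $N^{-3}$ to elements that are not very good;*

*(ii) every admissible word of length at most $2m$ is good with probability at least $1-N^{-2m}$.*

*Let $y\in G$ be random. With probability at least $1-5/N$, every irreducible $\rho$ with $D\ge N^{1/\sigma}$ satisfies*
$$\nu\Big(\rho(H_{x,y}),\frac1{1000K}\Big)\le\max\big(D^{-\sigma/8},\,N^{-m/4}\big).$$

*Proof.* Sample $a_1,b_1,\dots,a_N,b_N$ independently from $\mu=\mu_t$, and put
$$z_i=a_iyb_i,\qquad Z=\frac1{2N}\sum_{i=1}^N(z_i+z_i^{-1}).$$

*Step 1: $Z$ is close to its mean.* Condition on $y$, and apply (F5) with both signs in the regular representation. Except with probability $2|G|e^{-\sqrt N/8}\le1/N$, in every unitary representation,
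$$\big\|Z-\tfrac12\mu(y+y^{-1})\mu\big\|\le N^{-1/4}.\tag{4}$$

*Step 2: $Z$ has few large eigenvalues.* For $i\ne j$, the elements $a_i^{-1}a_j$ and $b_ib_j^{-1}$ have law $\mu_{2t}$. By (i), all of them are very good except with probability $2/N$. Fix such $a_i,b_i$.

Every nontrivial reduced word in the $z_i$ is now an admissible word in $y$ of the same length. Indeed, critical indices arise only from $z_iz_j^{-1}$ and $z_i^{-1}z_j$ with $i\ne j$, and their constants are $b_ib_j^{-1}$ and $a_i^{-1}a_j$.

For $1\le\ell\le m$, consider all strings of length $2\ell$ in the symbols $z_i^{\pm1}$. Let $\beta_\ell$ be the proportion that are nontrivial in $F_N$ and whose value in $G$ is not good. By (ii), $\mathbb E\beta_\ell\le N^{-2\ell}$. So except with probability $\sum_\ell N^{-\ell}\le2/N$, we have $\beta_\ell\le N^{-\ell}$ for all $\ell\le m$. The rest of the proof is deterministic.

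Given $\rho$, take $\ell=\min(m,\lfloor\sigma\log D/\log N\rfloor)\ge1$. By (F4) and (F2),
$$\tau(Z^{2\ell})\le(2/N)^\ell+\beta_\ell+D^{-\sigma}\le(4/N)^\ell.$$
Hence the proportion of eigenvalues of $\rho(Z)$ that are at least $N^{-1/4}$ is at most
$$(4/\sqrt N)^\ell\le N^{-\ell/4}\le\max(D^{-\sigma/8},N^{-m/4}).\tag{5}$$

*Step 3: small eigenvalues of $H_{x,y}$ give large eigenvalues of $Z$.* Let $W$ be the span of the eigenvectors of $H_{x,y}$ with eigenvalue below $1/(1000K)$. Let $P$ be the spectral projection of $H_x$ onto $[0,1/(10K)]$.

For a unit vector $v\in W$, put $u=Pv$. Then $\|v-u\|\le1/10$ and $\|yv-v\|\le1/10$. So $\|u\|\ge9/10$ and $\|yu-u\|\le3/10$, which gives $\operatorname{Re}\langle yu,u\rangle\ge\|u\|^2/2$.

Put $u'=e^{tH_x}u$. Then $\mu u'=u$ and $\|u'\|\le N^{1/10}\|u\|$. By (4), since $N$ is large,
$$\langle Zu',u'\rangle\ge\operatorname{Re}\langle yu,u\rangle-N^{-1/4}\|u'\|^2\ge\big(\tfrac12N^{-1/5}-N^{-1/4}\big)\|u'\|^2\ge N^{-1/4}\|u'\|^2.$$
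The linear map $e^{tH_x}P$ is injective on $W$. By min–max, $\dim W/D$ is at most the bound in (5).

The conclusion does not involve the $a_i,b_i$, so it holds with the stated probability over $y$ alone. $\square$

## 6. Bootstrapping

Say that $x$ *has gap $\gamma$ up to level $r$* if $\rho(H_x)\ge\gamma$ for every nontrivial irreducible $\rho$ with $D\le Q^r$. We always take $\gamma\le1$. Adding generators preserves this property.

**Lemma 11.** *Suppose $x$ has gap $\gamma$ up to level $r$, where $r$ is an integer with $1\le r\le n^{1-6\delta}$. Put $t=\gamma^{-1}r\log Q$. Then $\mu_{2t}$ gives mass at most $Q^{-r/2}$ to elements that are not very good. Moreover,*
$$\tau(\rho(\mu_{2t}))\le2Q^{-\sigma r}\quad\text{for every nontrivial irreducible }\rho.\tag{6}$$

*Proof.* Let $G$ act on $r$-tuples of distinct points, or on $r$-dimensional subspaces of $V$. This set has at most $Q^r$ elements. Let $\omega$ be the number of orbits. Taking the trace in the permutation representation, the expected number of fixed points under $\mu_{2t}$ is at most $\omega+Q^re^{-2\gamma t}\le\omega+1$.

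For $A_n$ we have $\omega=1$. An element that is not very good fixes at least $(n^{1-3\delta}/2)^r\ge2Q^{r/2}$ tuples.

A classical $G$ has index at most $4q$ in the full linear or isometry group, so Witt's lemma gives $\omega\le4q^{r^2+r+1}$. An element that is not very good fixes every $r$-subspace of its largest eigenspace. There are at least $q^{r(3n/4-r)}\ge(\omega+1)Q^{r/2}$ of these.

Markov's inequality proves the first claim in both cases. If $D\le Q^r$, then $\tau(\mu_{2t})\le e^{-2\gamma t}=Q^{-2r}$. Otherwise (F2) gives $\tau(\mu_{2t})\le Q^{-r/2}+Q^{-\sigma r}$. This proves (6). $\square$

**Proposition 12.** *There are $k=k(\delta)$ and $\gamma=\gamma(\delta)>0$ such that a random $x\in G^k$ w.h.p. has gap $\gamma$ up to level $n^{1-6\delta}$.*

*Proof.* Put $r_0=\lceil42/\sigma\rceil$. We first reach level $r_0$. By Corollary 7, it suffices to find a bounded random tuple that w.h.p. satisfies
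$$\nu(\rho(H),\gamma_0)\le D^{-\kappa}\quad\text{for all nontrivial irreducible }\rho\text{ with }D\le Q^{r_0},\tag{7}$$
for some constants $\gamma_0,\kappa>0$.

*Base case for $A_n$.* Take random $x\in G^2$ and put $Z=1-H_x/4$. By Lemma 8(a) and Markov's inequality, w.h.p. the following holds for all $\ell\le n^\delta/2$: the proportion of strings of length $2\ell$ that are nontrivial in $F_2$ and not good is at most $n^{-r_0}$.

For $1<D\le n^{r_0}$, take $\ell=\lceil4\sigma\log D\rceil$. By (F4) and (F2),
$$\tau(Z^{2\ell})\le(3/4)^\ell+n^{-r_0}+D^{-\sigma}\le3D^{-\sigma}.$$
Thus $\nu(H_x,1/10)\le3D^{-\sigma}(40/39)^{2\ell}\le D^{-\sigma/2}$, which is (7).

*Base case for classical groups.* Take random $x\in G^2$ and put
$$N=\big\lceil\max(n^{10},q^{1/20})\big\rceil,\qquad t=5\log N,\qquad m=\Big\lfloor\frac{\log Q}{10^4\log N}\Big\rfloor.$$
For large $n$, uniformly in $q$,
$$N\ge(\log|G|)^3,\qquad N^{1/\sigma}\le Q^{1/3},\qquad 1\le m\le n/500,\qquad N^{m/4}\ge Q^{10^{-5}}.$$

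A nontrivial reduced word of length at most $(\log N)^2$ fails to be very good with probability at most $N^{-5}$. This follows from Lemma 8(b) if $q\le n^{200}$, and from Lemma 9 otherwise.

By (F4), the continuous-time walk on $F_2$ is at the identity at time $2t$ with probability at most $e^{-2t(4-2\sqrt3)}\le N^{-5}$. Its number of steps is Poisson with mean $40\log N$, and exceeds $(\log N)^2$ with probability at most $N^{-5}$. So the expected mass that $\mu_{2t}$ gives to elements that are not very good is at most $3N^{-5}$. Hence hypothesis (i) of Proposition 10 holds w.h.p.

Hypothesis (ii) follows from Lemma 8(b), since $2m\le n/250$ and $Q^{-1/8}\le N^{-2m}$. Every nontrivial degree is at least $N^{1/\sigma}$ by (F1). So Proposition 10 gives (7) with three generators and $\kappa=\min(\sigma/8,10^{-5}/r_0)$.

*Inductive step.* Suppose $x$ has gap $\gamma$ up to an integer level $r\in[r_0,n^{1-6\delta}]$. Put
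$$N=\lfloor Q^{\sigma r/6}\rfloor,\qquad m=\lfloor n^\delta/2\rfloor,\qquad t=\gamma^{-1}r\log Q,\qquad K=\frac7{\gamma\sigma}.$$
Then $N\ge Q^{\sigma r/7}\ge Q^6\ge(\log|G|)^3$ and $t\le K\log N$. Lemma 11 gives (i). Lemma 8(a) gives (ii), because $N^{2m}\le Q^{rn^\delta}\le Q^{n^{1-5\delta}}$.

We also have $N^{1/\sigma}\le Q^r$ and $N^{m/4}\ge Q^{\sigma rn^\delta/84}$. By Proposition 10, one more random generator $y$ gives w.h.p.
$$\nu\big(\rho(H_{x,y}),1/(1000K)\big)\le D^{-\sigma/84}\qquad\text{whenever }Q^r<D\le Q^{rn^\delta}.$$
By Corollary 7, boundedly many further generators give w.h.p. gap $1/(2000K)$ up to level $r\lfloor n^\delta\rfloor$.

After at most $2/\delta$ steps the level exceeds $n^{1-6\delta}$. The number of generators used and the final gap are bounded in terms of $\delta$ alone. $\square$

**Proof of Theorem 3.** Take $6\delta\le\varepsilon$ in Proposition 12, and use $|G|\le Q^n$. $\square$

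For the rest of the paper, take $k$ and $\gamma$ from Proposition 12, and put
$$r=\lfloor n^{1-6\delta}\rfloor,\qquad t=\gamma^{-1}r\log Q.$$
Call $x\in G^k$ *successful* if it has gap $\gamma$ up to level $r$.

## 7. Proof of Theorem 2

Take $\delta=1/20$, so $r=\lfloor n^{7/10}\rfloor$, and put $\gamma'=\sigma\gamma/4$. If $x$ is successful, then (6) gives, for every nontrivial irreducible $\rho$,
$$\nu(\rho(H_x),\gamma')\le e^{2t\gamma'}\tau(\mu_{2t})\le2Q^{-\sigma r/2}.$$

Let $B=\lceil\log_{3/2}n\rceil$ and $J=\lceil8B/\gamma'\rceil$. Take $2J$ independent random $k$-tuples. By Markov's inequality, w.h.p. at least $J$ of them are successful. By (1), the sum $A$ of their operators $H$ then satisfies
$$\nu(\rho(A),8B)\le2JQ^{-\sigma r/2}\le\eta:=Q^{-\sigma r/3}$$
for all nontrivial irreducible $\rho$. Also $\eta^{(3/2)^B}\le\eta^n<1/|G|$.

Add $32B$ random generators and apply Proposition 6 to each such $\rho$. By (F1), the total failure probability is at most
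$$512B^2Q^{\sqrt n-\sigma r/12}\longrightarrow0.$$
So $k_1=2Jk+32B=O(\log n)$ random generators w.h.p. satisfy $\rho(H)\ge4B$ for all nontrivial irreducible $\rho$.

Given any $k_2\ge k_1$ random generators, form $\lfloor k_2/k_1\rfloor$ disjoint blocks of size $k_1$. W.h.p. at least half of the blocks have this property. The spectral gap is then at least $B/(2k_1)$, which is bounded below by an absolute constant. $\square$

## 8. Proof of Theorem 1

Take $\delta=\min(\varepsilon/8,1/20)$ and fix a successful $x$. We show that one further random generator $z$ suffices w.h.p.

**Step 1: a large conjugacy class with a useful power.** Put $s=\lfloor n^{1-7\delta}\rfloor$, and let $M$ be a power of $2$ in $[n^{7\delta},2n^{7\delta})$. Let $a=n$ for $A_n$ and $\mathrm{SL}_n(q)$. Otherwise let $a\ge n/2-1$ be the Witt index.

In the classical case, embed $A_a$ in $G$ by permuting a basis, or by permuting $a$ mutually orthogonal hyperbolic pairs. The image lies in $G$ because $A_a$ is perfect.

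Let $g\in A_a$ consist of $s$ three-cycles, an even number of $M$-cycles, and fewer than $2M$ fixed points. It has at most $s+n/M+2M=O(s)$ cycles. An element commuting with $g$ is determined by its values on $O(s)$ points or vectors. As $s/r=O(n^{-\delta})$, the class $\mathcal C=g^G$ has density
$$p=|C_G(g)|^{-1}\ge Q^{-O(s)}\ge Q^{-\sigma r/2}.$$

The power $u=g^M$ is a product of $s$ disjoint three-cycles. We claim that
$$Q^s\le|u^G|\le Q^{8s}\le Q^r.\tag{8}$$
For $A_n$ this follows from $|u^G|=n!/((n-3s)!\,3^ss!)$.

For classical $G$, the rank $d$ of $u-1$ is $2s$ or $4s$. There are at most $Q^{2d}$ matrices of rank $d$, which gives the upper bound. By (3), applied with $d$ queries, an ordered basis of $\operatorname{im}(u-1)$ has at least $q^{d(n-d-2)}$ images under $G$. So the subspace itself has at least $q^{d(n-2d-2)}\ge Q^s$ images, which gives the lower bound.

**Step 2: amplification.** This step resembles [N, Lemma 2.1]. Average over the measure-preserving maps $z\mapsto zh$:
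$$Tf(z)=\sum_{h\in G}\mu_t(h)f(zh).$$
Use the uniform probability measure on $G$. If $\chi$ is the character of an irreducible $\rho$, then $T\chi(z)=\operatorname{tr}(\rho(z)\rho(\mu_t))$. By Schur orthogonality these functions are mutually orthogonal, and $\|T\chi\|_2^2=\tau(\rho(\mu_{2t}))$.

So (6) gives $\|Tf\|_2^2\le2Q^{-\sigma r}\|f\|_2^2$ for every mean-zero class function $f$. Taking $f=\mathbf 1_{\mathcal C}-p$ and applying Chebyshev's inequality,
$$\mathbb P_z\big(T\mathbf 1_{\mathcal C}(z)<p/2\big)\le8Q^{-\sigma r}/p\le8Q^{-\sigma r/2}\longrightarrow0.$$

The walk defining $\mu_t$ takes more than $6kt$ steps with probability at most $e^{-t}\le Q^{-r}<p/2$. So w.h.p. there is a word $h$ in $x$, of length at most $6kt$, with $zh\in\mathcal C$. Then $(zh)^M$ lies in $u^G$ and has word length
$$O(Mr\log Q)=O(n^{1+\delta}\log Q).$$

**Step 3: covering the group.** Consider the Schreier graph of $x$ acting by conjugation on $u^G$. The action is transitive, and by (8) all its irreducible constituents have degree at most $Q^r$. So this graph has spectral gap at least $\gamma/2k$, and hence diameter $O(r\log Q)$. Together with Step 2, this shows that every element of $u^G$ has word length $O(n^{1+\delta}\log Q)$ in $(x,z)$.

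The centre of $G$ has order at most $n$. By (8), the image of $u^G$ in the simple quotient is a conjugacy class of size at least $Q^s/n$. By (F3), every element of that quotient is a product of $O(n/s)=O(n^{7\delta})$ elements of this class. Its diameter is therefore
$$O(n^{1+8\delta}\log Q)=O(n^\varepsilon\log|G|).\qquad\square$$
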